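\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assu}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tY}{\widetilde Y}
\newcommand{\EB}{\mathrm{tr}_B}
\newcommand{\kn}[1]{\|#1\|_{\diamond}}

\begin{document}
\title[Equipartition with a small heat bath]{Equipartition and level statistics for quantum systems coupled to a small heat bath}
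\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We couple a deterministic quantum system to a wide band random matrix bath that may be exponentially smaller than the system. If the system satisfies a Poincar\'e inequality, the eigenvalues converge to the sine process at every bulk energy, and eigenstate thermalization holds down to the level spacing. For the XX chain of $n$ spins a bath of $O(\log n)$ qubits suffices, and neighbouring eigenvectors distribute their energy in the same way up to an error $n^{C}2^{-n/2}$. For Heisenberg models in dimension $d\ge2$, with disorder of any strength, a bath of subextensive size suffices.
\end{abstract}
\maketitle

\section{Introduction}

Statistical mechanics predicts that a system in contact with a heat bath divides its energy among its parts according to the Gibbs distribution. When system and bath form one isolated quantum system, of dimension $N$, the accepted explanation has two parts. The eigenvalues should have the local statistics of a random matrix \cite{BGS}. Moreover, in a narrow energy window the matrix of an observable in the eigenbasis should be a multiple of the identity, up to errors of order $N^{-1/2}$. This is the eigenstate thermalization hypothesis (ETH) \cite{Deu,Sre}. A very small source of chaos is believed to be enough. Numerically, one impurity makes an integrable chain chaotic \cite{San,BLGR}, and in the avalanche theory of \cite{DRH} a small ergodic grain thermalizes a much larger disordered system. In this paper we prove both predictions for a deterministic system coupled to a small random matrix bath.

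More precisely, consider on $\C^q\otimes\C^{N/q}$ the Hamiltonian
\begin{equation}\label{H}
H=X_0\otimes 1+\ep\,1\otimes h+\sqrt\ep\sum_{a=1}^{\nu}X_a\otimes b_a .
\end{equation}
The $X_a$ are independent $q\times q$ GUE matrices, $h$ is the Hamiltonian of the system, and the $b_a$ are the operators through which it touches the bath. Such models have been used to study relaxation \cite{EG,LP}. The scaling is that of the singular coupling limit: in the units of $h$, the bath has bandwidth $\ep^{-1}$ and induces transitions at a rate of order one. Our main example is an XX chain of $n$ spins touched at one end, with $\ep^{-1}$ and $q$ polynomial in $n$. We show that the local statistics of $H$ are those of the GUE, and that eigenvectors $w_\alpha\ne w_\beta$ with $|\lambda_\alpha-\lambda_\beta|\le n^C/N$ satisfy
\begin{equation}\label{intro}
|(w_\alpha,Ow_\beta)|+|(w_\alpha,Ow_\alpha)-(w_\beta,Ow_\beta)|\le \frac{n^{C'}}{\sqrt N}
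\end{equation}
for any given bounded observable $O$ of the chain. We also compute the diagonal elements, and find that in every bulk eigenvector all bonds carry the same energy to leading order.

Equipartition for individual eigenvectors was proved by Bao, Erd\H os and Schnelli \cite{BES} when every component of the Hamiltonian is a Wigner matrix on the whole space. The fluctuations were identified in \cite{CEHK}. ETH with the optimal error is known for Wigner and Wigner-type matrices \cite{CES,ER}. Bulk universality is known for correlated mean-field matrices \cite{AEK}, for coupled Wigner blocks \cite{SYY} and for band matrices \cite{YY}. The local law for Kronecker matrices in \cite{AEKN} concerns the case opposite to ours, where the deterministic factor has bounded dimension. For exponentially large deterministic factors, convergence of the norm is known \cite{CGV}. Results for many-body models include the ramp of the spectral form factor \cite{BKP,Ipp} and a local law for the SYK model \cite{BC}, on scales far above the level spacing. We know of no earlier proof of sine statistics, or of \eqref{intro}, for a spin chain whose randomness is confined to logarithmically many qubits.

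The random matrix ensembles above have at least $N$ random parameters. Our Hamiltonian may have only $(\log N)^C$, so we cannot extract a GUE component from it. Instead we add a small part of $X_0$ as a Brownian motion and follow the resolvent along characteristics, as in \cite{SW,CEH,YY}. The quantities we follow are products of traces, called diagrams. Their insertions are contracted in pairs with the \emph{difference} between the covariance of $X_0\otimes 1$ and that of the $N\times N$ GUE. We show that each such contraction gives a small factor on all scales. Three facts close the resulting hierarchy. First, traces with three or more insertions decay along the flow. Second, a large diagram can be cut into boundedly many smaller ones at the cost of a power of $N$, which the gain from about $\log N$ contractions outweighs. Third, diagrams depend so regularly on the noise that Gaussian isoperimetry turns a bound in probability into one with a tiny exceptional set. To start the flow we use the polynomial method of \cite{CGTV,CGV}. To identify the limit we use the characterization of the sine process by loop equations, due to Bourgade and Huang \cite{BH}.

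In the next section we verify our hypothesis on the system for the XX chain. The results are stated in Section~\ref{s:def} and the tools are collected in Section~\ref{s:pre}. Section~\ref{s:thm} derives the main theorem from a proposition, which is proved in Sections~\ref{s:exp} and~\ref{s:pro}. Section~\ref{s:lat} treats lattices, and the appendix contains the estimates at the initial scale.

\section{A simple example: the XX chain}\label{s:xx}

We need to know that an operator which almost commutes with $h$ and with the $b_a$ is almost a multiple of the identity. Let $\av Z$ be the normalized trace and $\|Z\|_2^2=\av{Z^*Z}$, and set
\[
\Delta(Z)^2:=\|[h,Z]\|_2^2+\sum_a\|[b_a,Z]\|_2^2 .
\]

\begin{lem}\label{l:xx}
Let $h=\frac1{2n}\sum_{j<n}(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1})$ on $(\C^2)^{\otimes n}$, and let $b_1=\sigma_1^x/\sqrt2$, $b_2=\sigma^y_1/\sqrt2$. Then $\|Z-\av Z\|_2\le Cn^7\Delta(Z)$ for every $Z$.
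\end{lem}

\begin{proof}
Write $\Delta=\Delta(Z)$, and let $c_j$ be the Jordan--Wigner fermions. In terms of their Fourier modes, $2nh=\sum_k\omega_k\hat c_k^*\hat c_k$ with $\omega_k=4\cos\frac{\pi k}{n+1}$, and $c_1=\sum_k\varphi_k\hat c_k$ with $|\varphi_k|\ge cn^{-3/2}$. Let $c_1(t)$ be the Heisenberg evolution under $2nh$. Then
\[
\|[c_1(t),Z]\|_2=\|[c_1,Z(-t)]\|_2\le C(1+n|t|)\Delta .
\]
The $\omega_k$ are separated by $cn^{-2}$. Hence $\varphi_k\hat c_k=\int\psi_k(t)c_1(t)\,\dd t$ with $\int|\psi_k|\le C$ and $\int|t\psi_k|\le Cn^2$. It follows that $\|[\hat c_k,Z]\|_2\le Cn^{9/2}\Delta$ and $\|[c_j,Z]\|_2\le Cn^5\Delta$, and likewise for the adjoints. Each Pauli matrix is, up to a phase, a product of at most $2n$ Majorana operators, so its commutator with $Z$ has norm at most $Cn^6\Delta$. Averaging $Z$ over conjugations by Pauli matrices, one site after another, gives the claim.
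\end{proof}

\emph{Notation:} Constants $c,C>0$ do not depend on $N$, which is assumed large. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\rm HS}$ for the unnormalized Euclidean norm of a matrix or tensor. We identify a system operator $Z$ with $1\otimes Z$, and $\EB$ is the normalized partial trace over the bath. GUE matrices are normalized so that their limiting density is the semicircle law $\rho_{sc}$ on $[-2,2]$, with Stieltjes transform $m_{sc}$.

\section{Definitions and results}\label{s:def}

\begin{assu}\label{a}
The matrices $h,b_1,\dots,b_\nu$ are deterministic and Hermitian, with $\|h\|\le1$, $\sum_ab_a^2=1$ and $\nu\le\ep^{-1}$. They satisfy the Poincar\'e inequality
\begin{equation}\label{PI}
\ep\,\|Z-\av Z\|_2^2\le\Delta(Z)^2\qquad\text{for every system operator }Z.
\end{equation}
\end{assu}

All these objects, as well as $\ep$ and $q$, may depend on $N$. Let $\lambda_\alpha$ be the eigenvalues of \eqref{H} and $w_\alpha$ an orthonormal basis of eigenvectors. The inverse temperature of the bath at energy $E$ is $\beta(E):=\rho_{sc}'(E)/\rho_{sc}(E)$.

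\begin{thm}\label{main}
For any $\varrho,D>0$ there is a constant $C_*$ with the following property. Suppose that Assumption~\ref{a} holds and that
\begin{equation}\label{size}
\ep\le(\log N)^{-C_*},\qquad \ep^{-C_*}\le q\le\sqrt N .
\end{equation}
\begin{enumerate}
\item[(i)] For every fixed $E$ with $|E|\le2-\varrho$, the point process $\sum_\alpha\delta_{N\rho_{sc}(E)(\lambda_\alpha-E)}$ converges in distribution, as $N\to\infty$, to the determinantal process with kernel $\frac{\sin\pi(x-y)}{\pi(x-y)}$.
\item[(ii)] Let $O$ be a deterministic Hermitian system operator with $\|O\|\le1$. For large $N$, with probability at least $1-N^{-D}$, all $\lambda_\alpha,\lambda_\beta\in[-2+\varrho,2-\varrho]$ satisfy
\begin{gather}
\mathbf 1_{\alpha\ne\beta}|(w_\alpha,Ow_\beta)|+|(w_\alpha,Ow_\alpha)-(w_\beta,Ow_\beta)|\le\ep^{-5}\Big(|\lambda_\alpha-\lambda_\beta|+\frac1N\Big)^{1/2},\label{eth}\\
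(w_\alpha,Ow_\alpha)=\frac{\av{Oe^{-\beta(\lambda_\alpha)\ep h}}}{\av{e^{-\beta(\lambda_\alpha)\ep h}}}+O(\ep^2).\label{gibbs}
\end{gather}
\end{enumerate}
\end{thm}

Suppose that $h=\sum_\iota J_\iota h_\iota$, where the $h_\iota$ are distinct nontrivial products of Pauli matrices. Then \eqref{gibbs} gives
\[
(w_\alpha,h_\iota w_\alpha)=-\ep\beta(\lambda_\alpha)J_\iota+O(\ep^2).
\]
Thus the energy of the term $J_\iota h_\iota$ is proportional to $J_\iota^2$. This is the rule found in \cite{BES} for Wigner matrices, now for deterministic local terms.

\begin{cor}\label{c}
The conclusions of Theorem~\ref{main} hold in the following cases, with suitable constants $C_1,C_2$.
\begin{enumerate}
\item[(a)] The system is the XX chain of Lemma~\ref{l:xx}, $\ep=n^{-C_1}$, and the bath has $\lceil C_2\log n\rceil$ qubits.
\item[(b)] The system is a nearest-neighbour Heisenberg model on $\{1,\dots,n\}^d$, $d\ge2$, with arbitrary bounded fields, touched along one face as in Section~\ref{s:lat}. Here $\ep=n^{-C_1n}$, and the bath has $\lceil C_2n\log n\rceil$ qubits.
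\end{enumerate}
In both cases the factor $\ep^{-5}$ in \eqref{eth} is $N^{o(1)}$.
\end{cor}

Part (a) follows at once from Lemma~\ref{l:xx}.

\begin{rem}
The proof uses that the bath is Gaussian and that its band is much wider than that of the system. The Gibbs state in \eqref{gibbs} is therefore a high temperature state. The bound \eqref{eth} reaches the order $N^{-1/2}$ only for nearby energies. We have not optimized the powers of $\ep$.
\end{rem}

\section{Preliminaries}\label{s:pre}

\subsection{Known results}
Put $L:=\log N$. An event is \emph{overwhelming} if its probability is at least $1-e^{-L^5}$. We use three standard inequalities.

The noncommutative Khintchine inequality \cite{Pis} states that, for independent standard Gaussians $g_i$ and matrices $Z_i$ of size at most $N$,
\begin{equation}\label{NCK}
\Big(\E\Big\|\sum g_iZ_i\Big\|^p\Big)^{1/p}\le C\sqrt{L+p}\,\max\Big\{\Big\|\sum Z_iZ_i^*\Big\|,\Big\|\sum Z_i^*Z_i\Big\|\Big\}^{1/2}.
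\end{equation}
A continuous Hilbert space valued martingale, started at zero and with quadratic variation at most $Q$, stays below $L^3\sqrt Q$ with probability at least $1-Ce^{-cL^6}$ \cite{KS}. Finally, the $L^3$-neighbourhood of a set of standard Gaussian measure at least $1/2$ has measure at least $1-e^{-L^6/2}$ \cite{Led}.

We also use the case $\beta=2$ of the bulk convergence criterion in \cite[Section 1.1]{BH}.

\begin{thm}[Bourgade--Huang]\label{BH}
Let $s(w)=s_N(w)=c_N+\sum_\alpha(x_\alpha-w)^{-1}$, where $c_N\in\R$ and $x_1,\dots,x_N$ are random real points. Let $\Omega_N$ be events with $\P(\Omega_N)\to1$ such that $s(w)\mathbf 1_{\Omega_N}$ has all moments. Suppose that for each $p\ge1$, uniformly for $w_1,\dots,w_p$ in compact subsets of $\C\setminus\R$,
\[
\E\mathbf 1_{\Omega_N}\Big[(s(w_1)^2+1)\prod_{j\ge2}s(w_j)+\sum_{j\ge2}\partial_{w_j}\frac{s(w_1)-s(w_j)}{w_1-w_j}\prod_{l\ne1,j}s(w_l)\Big]=o(1)\big(1+\E\mathbf 1_{\Omega_N}\mathcal R^{p+1}\big),
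\]
where $\mathcal R=\max_j|s(w_j)|$. Then $\sum_\alpha\delta_{x_\alpha}$ converges in distribution, in the vague topology, to the sine process of intensity $1/\pi$.
\end{thm}

\subsection{Parameters and the global law}
We may assume that $D$ is large. Set
\[
K:=L^{C_K},\qquad\ell:=\lceil L/\log K\rceil,\qquad\delta:=K^{-A},\qquad T:=\ep^5 .
\]
The constants are chosen in the following order.
\begin{itemize}
\item $A$ is a large absolute constant, and $D'$ is large depending on $D$. Exponents $C$ in $N^C$, $K^C$ and $L^C$ are absolute and do not depend on $A$. Constants implicit in $O(\ell)$ may depend on $A$ and $D'$ only.
\item $C_K$ is so large that each of the finitely many factors $L^{O(\ell)}$ below is at most $N$. This is possible since $N\le K^\ell\le N^2$.
\item $C_*$ is so large that $\ep$ is below any power of $\delta$ that we need, and $q^{-1}$ is below any power of $\ep$ that we need.
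\end{itemize}

We introduce Hermitian matrices $Y_i$ indexed by $I=I_V\cup\{*\}\cup I_W$. For $i\in I_V$ let $Y_i=x_i\otimes1$, where $(x_i)$ is a basis of the Hermitian $q\times q$ matrices with $\Tr x_ix_j=\delta_{ij}/q$ and $x_1=q^{-1}\cdot1$. Let $(Y_i)_{i\in I_W}$ be a basis of the Hermitian $N\times N$ matrices with $\Tr Y_iY_j=\delta_{ij}/N$. Put $Y_*=\ep^4O$. Then
\[
\sum_{I_V}Y_iZY_i=\EB Z,\qquad\sum_{I_W}Y_iZY_i=\av Z .
\]
Let $H_0$ be \eqref{H} with $X_0$ multiplied by $\sqrt{1-T}$, and let
\[
H_t:=H_0+\sum_{i\in I_V}B_i(t)Y_i ,
\]
with independent Brownian motions $B_i$ and the natural filtration $(\mathcal F_t)$. Then $H_T$ has the law of $H$. Let $m_\ep$ be the Stieltjes transform of the semicircle law of variance $1+\ep$. The next lemma is proved in the appendix.

\begin{lem}\label{l:glob}
With probability at least $1-N^{-D'}$, for all $t\le T$ we have $\|H_t\|\le3$ and
\begin{equation}\label{glob}
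\|\EB(H_t-z)^{-1}-m_\ep(z-\ep h)\|\le C\ep^2,\qquad|\Re z|\le2-\varrho/4,\quad\ep^{14}\le\Im z\le1 .
\end{equation}
\end{lem}

\subsection{Diagrams}
A \emph{frame} consists of
\begin{itemize}
\item a Hermitian matrix $H$ and a point $z=E+\ii\eta$ with $\eta\le1$ and $k:=N\eta\ge\delta^{-10}$;
\item a number $\mu$ with $|\mu|=1$ and $\kappa:=\Im\mu\ge c$;
\item a vector $a\in\R^I$ that vanishes on $I_W$, with $|a_i|\le\|Y_i\|$ and $|a|\le2\ep^4$.
\end{itemize}
In a frame we put
\[
u:=\eta(H-z)^{-1},\qquad v:=uu^*=\Im u,\qquad\tau:=k^{-1}\Tr,\qquad\tY_i:=\eta^{-1/2}(Y_i-a_i).
\]
We call the $\tY_i$ \emph{letters}. The \emph{segments} are $u^j$ and $u^{*j}$, of degree $j\ge1$, and $v$, of degree $2$. Since $uu^*=(u-u^*)/2\ii$, a product of two segments is a linear combination of segments of degree at least two. The absolute values of the coefficients sum to at most one, and the total degree does not increase. We expand products in this way without further mention.

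A \emph{loop} is an expression $\tau(f_1\tY_{i_1}\cdots f_r\tY_{i_r})$ with $r\ge1$ and with segments $f_j$, at least one of which has degree at least two. It is \emph{short} if $r\le2$, and \emph{long} otherwise. A \emph{chord} joins two letters by giving them the same index. For an \emph{ordinary} chord we then apply $\sum_{i\in I_V}-\sum_{i\in I_W}$. For an \emph{observable} chord we set $i=*$.

A \emph{diagram} $\Gamma$ is a product of loops in which all letters are paired by chords. We write $m=m(\Gamma)$ for the number of chords, $\deg\Gamma$ for the total degree, and
\[
[\Gamma]:=2^{-\deg\Gamma}|\Gamma| .
\]
The empty diagram equals $1$. In an \emph{open} diagram some letters are unpaired. It is a tensor in their indices, and $|\Gamma|$ then means $\|\Gamma\|_{\rm HS}$. The \emph{tadpoles} are $\tau(u)-\mu$ and $\tau(u^j)$, $j\ge2$, together with their conjugates. We use the notation $[\,\cdot\,]$ for them too.

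Products and conjugates of diagrams are diagrams. Taking powers, we see that a bound $[\Gamma]\le x^m$ for $M/2<m\le M$ implies the same bound for $m\le M$. We also have the crude bound $|\Gamma|\le N^{5m}$. It makes all the bounds on $[\Gamma]$ below trivial when $\deg\Gamma>L^3$. The number of diagrams with $m=O(\ell)$ and $\deg\Gamma\le L^3$ is $L^{O(\ell)}\le N$.

\begin{defn}
A frame satisfies $\mathbf L(\theta,M)$ if $[\Gamma]\le\delta^{\theta m}$ for all diagrams with $m\le M$. It satisfies $\mathbf S$ if $\|H-z\|\le N$ and $[\Gamma]\le\delta^\theta$ in the following cases, where open indices range over $I_V\cup\{*\}$:
\begin{itemize}
\item $\theta=0.3$ for tadpoles;
\item $\theta=1.1$ for open loops with one letter;
\item $\theta=1.2$ for loops with two letters, either open or joined by a chord.
\end{itemize}
A frame is \emph{regular} if it satisfies $\mathbf S$ and $\mathbf L(0.9,\ell)$.
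\end{defn}

Sums over $I_W$ split a loop or merge two loops:
\begin{equation}\label{rule}
\sum_{I_W}\tau(X\tY_iX'\tY_i)=\tau(X)\tau(X'),\qquad\sum_{I_W}\tau(X\tY_i)\tau(X'\tY_i)=k^{-2}\tau(XX').
\end{equation}

\begin{lem}\label{l:open}
Suppose that $[\,\cdot\,]\le1$ for all tadpoles. If $\Gamma$ has $m$ chords and $j$ open letters, then
\[
[\Gamma]^2\le C^{j}\max\{[\Gamma']:\ 2m\le m(\Gamma')\le2m+j\}.
\]
If $\Gamma$ is a single loop with $m+j\le4$ and $\mathbf L(\theta,\ell)$ holds, then $[\Gamma]\le C(\delta^{\theta(m+j/2)}+k^{-1})$. In this case the entries with an open index in $I_W$ contribute at most $Ck^{-1}$.
\end{lem}

\begin{proof}
In $|\Gamma|^2$, corresponding open letters of $\Gamma$ and $\overline\Gamma$ are summed over $I$. Such a sum is an ordinary chord, plus an observable chord, plus $2\sum_{I_W}$. Remove the sums over $I_W$ by \eqref{rule}. This leaves diagrams and at most $2j$ factors $\tau(f)$, each bounded by $C2^{\deg f}$. If $\Gamma$ is a single loop, the first sum over $I_W$ merges two loops and gives the factor $k^{-2}$.
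\end{proof}

We often use the following consequence of the Cauchy--Schwarz inequality. If each index of a tensor network is shared by two different tensors, then its value is at most the product of their Euclidean norms.

\subsection{Three deterministic lemmas}
The first lemma bounds large diagrams by smaller ones. It will allow us to truncate the hierarchy.

\begin{lem}\label{l:amp}
There is an absolute constant $C_0$ with the following property. Assume $\mathbf S$, and let $\ell\le M=O(\ell)$ and $\Lambda\le N^{-C_0}$. If $[\Gamma]\le1$ for $m\le M$ and $[\Gamma]\le\Lambda$ for $10^{-4}M\le m\le M$, then $[\Gamma]\le\Lambda^2$ for $M<m\le2M$.
\end{lem}

\begin{proof}
List the $2m$ letters loop after loop, each with its preceding segment. Cut the list into $100$ consecutive blocks of at most $m/50+1$ letters. Any ten blocks meet fewer than $m/2$ chords. By the pigeonhole principle, some one or two of the other blocks together contain both ends of at least $10^{-4}m/2$ chords. We can therefore choose six disjoint \emph{pieces} one after another, each consisting of one or two blocks and containing that many chords. Every remaining block is a piece by itself.

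A piece consists of complete loops and at most four arcs of loops. After summing its internal indices, it is a tensor in its unpaired letters and in the matrix indices at the ends of its arcs. Thus $|\Gamma|$ is at most the product of the Euclidean norms of the pieces. Multiply every arc by $u$. This costs a factor $N^C$, because $\|u^{-1}\|\le N^2$. In the squared norm of a piece, each arc now closes up with its adjoint into $k$ times a loop.

As in the proof of Lemma~\ref{l:open}, this squared norm is a combination of diagrams. They have at most $m/25+2\le M$ chords. For the six chosen pieces they have at least $10^{-4}M$ chords. Hence $[\Gamma]\le N^C\Lambda^3\le\Lambda^2$.
\end{proof}

The hypothesis of the lemma passes from $M$ to $2M$. After $14$ doublings it holds with $\Lambda^2$ in place of $\Lambda$. Since $\delta^\ell\le N^{-A}$, in a regular frame we obtain
\begin{equation}\label{big}
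[\Gamma]\le1\quad\text{for }m=O(\ell),\qquad[\Gamma]\le N^{-C'}\quad\text{for }C''\ell\le m=O(\ell),
\end{equation}
where $C'$ is any given constant and $C''=C''(C')$.

Next we turn to operator norms. For $g\in\R^I$ and $y\ge\eta$ write
\[
Y(g):=\sum_ig_i(Y_i-a_i),\qquad\widehat Y(g):=\eta^{-1/2}|u|^{1/2}Y(g)|u|^{1/2},\qquad u_y:=y(H-E-\ii y)^{-1}.
\]
Let $g$ be a standard Gaussian vector, and let $x$ be any unit vector supported on $I_V\cup\{*\}$. We say that a frame satisfies $\mathbf W$ if
\[
\tau(|u|)\le K^C,\qquad(\E\|\widehat Y(g)\|^L)^{1/L}\le K^C,\qquad\|\widehat Y(x)\|\le K^C\delta^{0.45}.
\]
This implies, in any degree,
\begin{equation}\label{triv}
|\Gamma|\le K^{Cm},\qquad m=O(\ell).
\end{equation}
Indeed, an ordinary chord is the expectation of the insertion of $\sum_{I_V}g_i\tY_i+\ii\sum_{I_W}g_i\tY_i$ at both of its ends. Every segment supplies a factor $|u|^{1/2}$ to each of its two neighbours. A segment of degree at least two has one more factor $|u|$, which bounds the trace.

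\begin{lem}\label{l:W}
Consider regular frames numbered $0,\dots,J$, with $J\le\ell$, that share a matrix $H$ obeying \eqref{glob} and $\|H\|\le3$. Suppose that $|E_0|\le2-\varrho/4$ and $|E_j-E_0|\le N^{-19}$. Suppose also that $\eta_j\le2\eta_{j'}$ for $j\le j'$, that $\eta_{j+1}\le2K\eta_j$, and that $\eta_J\ge T/K$. Then frame $0$ satisfies $\mathbf W$, and for all $y\ge\eta_0$
\begin{equation}\label{scales}
\av{|u_y|^2}\le K^Cy,\qquad\|u_y^*Y(x)u_y\|\le K^C\delta^{0.45}\sqrt y,\qquad(\E\|u_y^*Y(g)u_y\|^L)^{1/L}\le K^C\sqrt y .
\end{equation}
If $J=0$, regularity is not needed.
\end{lem}

\begin{proof}
In one regular frame put $Z_i=u^*\tY_iu$ and $\Phi(X)=(\sum_{I_V}-\sum_{I_W})Z_iXZ_i$. The map $\Phi$ is self-adjoint for the Hilbert--Schmidt product. Let $p\in\{\ell-1,\ell\}$ be even. Each of $\Tr\Phi^p$, $\Tr\Phi(1)^p$ and $\Tr Z_*^{2p}$ is $k$ or $k^2$ times a diagram with $p$ chords. Therefore $\|\Phi\|_{\rm HS\to HS}$, $\|\Phi(1)\|$ and $\|Z_*\|^2$ are at most $K^C\delta^{0.9}$. Adding back the sums over $I_W$, we get for unit vectors $\psi,\psi'$
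\[
\sum_{I_V}|(\psi,Z_i\psi')|^2\le K^C\delta^{0.9}+k^{-1},\qquad\Big\|\sum_IZ_i^2\Big\|\le C .
\]
Together with \eqref{NCK} and $\tau(v)\le C$, this proves \eqref{scales} for frame $j$ at $y=\eta_j$.

The identity $4v^2=2v-u^2-u^{*2}$ and $\mathbf S$ give $\|v\|\ge\tau(v^2)/\tau(v)\ge1/3$. We also have $|u^{(j)}|\le C|u^{(j+1)}|$. Multiply the matrices $Y(x)$ of frames $j$ and $j+1$ on both sides by $|u^{(j)}|$, and subtract. This shows that
\[
|a^{(j+1)}-a^{(j)}|\le K^C\delta^{0.45}\sqrt{\eta_{j+1}} .
\]
For $\eta_0\le y\le\eta_J$ we now obtain \eqref{scales} from a frame with $y\le\eta_j\le2Ky$. For $y\ge T/K$ it follows from \eqref{NCK}, from $\|Y(x)\|\le4\ep^4$, and from the bound $\|\EB|u_y|^2\|\le Cy$ given by \eqref{glob}.

Let $Q_j$, $0\le j\le CL$, be the spectral projections onto $2^j\le|H-z|/\eta<2^{j+1}$. If $\|u_y^*Xu_y\|\le\lambda\sqrt y$ at the dyadic scales $y=2^j\eta$, then
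\[
\eta^{-1/2}\big\|Q_j|u|^{1/2}X|u|^{1/2}Q_l\big\|\le C\lambda\,2^{-\min(j,l)/2}.
\]
Moreover $\tau(Q_j|u|)\le K^C$. Summing over $j$ and $l$ gives $\mathbf W$.
\end{proof}

The last lemma shows that our bounds survive small changes of the frame.

\begin{lem}\label{l:stab}
Let a frame satisfy $\mathbf S$, $\mathbf W$ and $\mathbf L(0.99,6\ell)$. Consider a second frame with the same $\eta$ and with $H'-E'=H-E+B$, where $B=Y(x)+e$ for some $x\in\R^{I_V}$ and $e\in\R$. If
\[
|x|\le K\sqrt\eta,\qquad|e|\le\delta^{1/2}\eta,\qquad|a'-a|\le\delta\sqrt\eta,
\]
then the second frame satisfies $\mathbf L(0.95,\ell)$.
\end{lem}

\begin{proof}
It suffices to treat $\ell/2<m\le\ell$ and $\deg\Gamma\le L^3$. Let $\Gamma(\omega)$ be the diagram with centring $a'$ in which $u$ and $u^*$ are replaced by $\eta(H+\omega B-z)^{-1}$ and $\eta(H+\omega B-\bar z)^{-1}$. We have to bound $\Gamma(1)$.

For complex $|\omega|\le\delta^{-0.3}$, property $\mathbf W$ gives $|\omega|\eta^{-1}\||u|^{1/2}B|u|^{1/2}\|\le L^{-4}$. Both resolvents are then of the form $|u|^{1/2}X|u|^{1/2}$ with $\|X\|\le1+2L^{-4}$. So $\Gamma(\omega)$ is analytic, and the proof of \eqref{triv} bounds it by $K^{C\ell}$. By Cauchy's estimate, the Taylor terms of order above $4\ell$ contribute at most $K^{C\ell}\delta^{1.2\ell}\le\delta^\ell$ at $\omega=1$.

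In the lower Taylor coefficients, write each letter as $\tY_i-(a_i'-a_i)/\sqrt\eta$ and expand. This gives $L^{O(\ell)}$ terms. Consider a term in which $n$ chords have lost one or both of their letters. Apart from factors $\tau(f)$, it is an open diagram of the first frame with $m-n$ chords and at most $n+4\ell$ open letters. It is tested against unit vectors and multiplied by at most $\delta^nK^{4\ell}$. By Lemma~\ref{l:open}, the sum of all these terms is at most $N^C2^{\deg\Gamma}\delta^{0.99m}$. The claim follows because $\delta^{0.04m}\le N^{-A/50}$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:thm}

In this section $z=E+\ii\eta$ with $\eta=\delta^{-10}/N$, so $k=\delta^{-10}$ is a power of $\log N$. For $i\in I_V\cup I_W$ put
\[
\bar a_i:=\tau(vY_i)/\tau(v),\qquad Y_i^\circ:=Y_i-\bar a_i .
\]
Since $\bar a_i$ is the expectation of $Y_i$ in a state, $\sum_{I_V}\bar a_i^2\le1/q$. A \emph{centred diagram} is a diagram with ordinary chords in which all letters, including those of $I_W$, are replaced by $Y_i^\circ/\sqrt\eta$. Our main technical result is the following.

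\begin{pro}\label{p}
With probability at least $1-N^{-2D}$, the following hold for all $|E|\le2-\varrho$.
\begin{enumerate}
\item[(a)] $\av{(H-z)^{-1}}=m_{sc}(E+\ii0)+o(1)$.
\item[(b)] There is $o_E\in\R$ such that $\|u_y^*(O-o_E)u_y\|\le\ep^{-4}K^C\sqrt y$ and $\av{|u_y|^2}\le K^Cy$ for all $y\ge\eta$.
\item[(c)] Every centred diagram with one or two chords and degree at most $20$ is $O(k^{-50})$.
\end{enumerate}
\end{pro}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Apply (b) with $E=\lambda_\alpha$ and $y=|\lambda_\alpha-\lambda_\beta|+\eta$. This gives \eqref{eth}. Taking $\beta=\alpha$ also gives $|(w_\alpha,Ow_\alpha)-o_E|\le\ep^2$. Now take $y=\ep^{14}$ and decompose the spectrum dyadically around $E$. By (b),
\[
|\av{(O-o_E)\Im(H-E-\ii y)^{-1}}|\le\ep^{-4}K^C\sum_{j\ge0}2^{-j}(2^jy)^{1/2}\le\ep^2 .
\]
By \eqref{glob},
\[
\EB\Im(H-E-\ii y)^{-1}=\Im m_\ep(E+\ii0)\,(1-\ep\beta(E)h)+O(\ep^2).
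\]
These two relations determine $o_E$ up to $O(\ep^2)$ and prove \eqref{gibbs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Let $\mu=m_{sc}(E+\ii0)$ and $\kappa=\pi\rho_{sc}(E)$. Write $G(\cdot)$ for the resolvent of $H$, and put
\[
s(w):=\kappa^{-1}\Big(\Big\langle G\Big(E+\frac w{N\kappa}\Big)\Big\rangle-\Re\mu\Big),\qquad G_j:=G\Big(E+\frac{w_j}{N\kappa}\Big),\qquad G_0:=G(z).
\]
We verify the hypothesis of Theorem~\ref{BH}. Write $X_0\otimes1=\sum_{I_V}g_iY_i$ and $H'=H-X_0\otimes1$. Let $\Omega_N$ be the event on which the conclusions of Proposition~\ref{p} hold, $|g_1|\le L$, and $\|H'\|\le\ep^{1/3}$. By \eqref{NCK}, $\P(\Omega_N^c)\le N^{-D}$.

\emph{Integration by parts.} Let $\chi$ be a smooth function of $\tau(v)$, supported in $[\kappa/2,2\kappa]$ and equal to one near $\kappa$. Set
\[
F:=\prod_{j\ge2}s(w_j),\qquad\xi_i:=\av{(G_1-G_0)Y_i^\circ}F\chi .
\]
Let $\partial_i^\circ$ and $\partial_{\bf1}$ be the derivatives in $H$ along $Y_i^\circ$ and along the identity. Since $qY_1=1$, Gaussian integration by parts gives
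\begin{equation}\label{ibp}
\E\sum_{I_V}\xi_i(g_i-q\bar a_ig_1)=\E\sum_{I_V}(\partial_i^\circ\xi_i-\xi_i\partial_{\bf1}\bar a_i).
\end{equation}
On the support of $\chi$ we have $\mathcal R\le Ck$. Both integrands are thus at most $N^Ck^{Cp}(1+|g|)$, and $\Omega_N^c$ contributes $o(1)$. From now on we work on $\Omega_N$, where $\chi=1$ and its derivative vanishes. Note that
\[
\partial_i^\circ\bar a_i=-\frac{\Im\av{G_0Y_i^\circ G_0Y_i^\circ}}{\Im\av{G_0}},\qquad\partial_{\bf1}\bar a_i=-\frac{\Im\av{G_0^2Y_i^\circ}}{\Im\av{G_0}} .
\]

\emph{Replacing $I_V$ by $I_W$.} For $j\ge1$, the resolvent identity shows that $\eta G_j-u$ and $(\eta G_j)^2$ have the form $cu^2+uXu$, with $|c|\le2$ and $\|X\|_{\rm HS}\le Ck^3$. Apply $\sum_{I_V}-\sum_{I_W}$ to any summand on the right of \eqref{ibp}. Up to factors bounded by $C(1+\mathcal R)^p$, we obtain centred diagrams with one chord in which at most two segments are replaced by $uXu$. Every loop has the required segment of higher degree, since the term containing only $u$ cancels in $G_1-G_0$ or in the imaginary part.

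Remove the matrices $X$ by the Cauchy--Schwarz inequality. Each expression is then at most $Ck^6$ times the square root of a centred diagram with two chords. By (c), we may replace $I_V$ by $I_W$ on the right of \eqref{ibp}, with an error $o(1)(1+\mathcal R)^p$.

\emph{The right side.} Put $\rho=\Im G_0/\Im\av{G_0}$. For functions $f,f'$ of $H$,
\begin{align*}
\sum_{I_W}\av{fY_i^\circ f'Y_i^\circ}&=\av f\av{f'}+O\Big(\frac{\av{|ff'|}}{Nk}\Big),\\
\sum_{I_W}\av{fY_i^\circ}\av{f'Y_i^\circ}&=N^{-2}\av{(f-\av f\rho)(f'-\av{f'}\rho)} .
\end{align*}
We have $\av{|G_j|^2}\le CN(1+\mathcal R)$, while $\|G_0\|$, $\|\rho\|$, $\av{|G_0|^2}$ and $\av{\rho^2}$ are $O(N/k)$. Up to errors $o(1)(1+\mathcal R)^2$, the derivative of $\av{(G_1-G_0)Y_i^\circ}$ therefore contributes $F$ times
\[
-\av{G_1}^2+\av{G_0}^2+2\av{G_1-G_0}\Re\av{G_0}=-\av{G_1-G_0}\av{G_1-G_0^*}.
\]
By (a), this equals $-\kappa^2(s(w_1)^2+1)$ up to the same error. The derivative of $s(w_j)$ contributes $\prod_{l\ne1,j}s(w_l)$ times
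\[
-\frac{\av{G_1G_j^2}}{\kappa N^2}=-\kappa^2\partial_{w_j}\frac{s(w_1)-s(w_j)}{w_1-w_j},
\]
up to an error $O(k^{-1/2}(1+\mathcal R)^2)$. The term with $\partial_{\bf1}\bar a_i$ is $O(k^{-1}(1+\mathcal R)^p)$.

\emph{The left side.} We have $\sum_{I_V}g_iY_i^\circ=X-\av{\rho X}$ with $X=H-E-H'$. The part $H-E$ contributes $O(k^2/N)|F|$. The part $H'$ contributes $O(k\ep^{1/3})|F|$, because $\av{|G_1-G_0|}\le Ck$. The replacement of $I_V$ by $I_W$ also gives $\sum_{I_V}|\xi_i|^2\le k^CN^{-1}|F|^2$. Hence the term containing $g_1$ is at most $Lk^C\sqrt{q/N}\,|F|$. All three contributions are $o(1)|F|$.

Thus \eqref{ibp} is the hypothesis of Theorem~\ref{BH} for $x_\alpha=N\kappa(\lambda_\alpha-E)$. Rescaling by $\pi$ proves (i).
\end{proof}

\section{Computation of the expectation}\label{s:exp}

Fix $E_0$ in the bulk and a final scale $y\in[\delta^{-10}/N,T]$. Put $\mu=m_{sc}(E_0+\ii0)$. The \emph{characteristic} with label $(E_0,y)$ is the process of frames with matrix $H_t$ and
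\begin{equation}\label{char}
\eta_t=y+\kappa(T-t),\qquad\dd E_t=\sum_{I_V}a_i\,\dd B_i-\Re\mu\,\dd t,\qquad\dd a_i=\tau\big(v(Y_i-a_i)\big)\frac{\dd t}{\eta_t} .
\end{equation}
Here $i\in I_V\cup\{*\}$ and $a(0)=0$. The last equation reads $\dd a=\tau(v)(\bar a-a)\dd t/\eta$, with $\bar a_i=\tau(vY_i)/\tau(v)$. So $a$ is a convex combination of $0$ and of earlier values of $\bar a$, and it obeys the bounds required of a frame. The random motion of $E_t$ follows the collective motion of the nearby eigenvalues, which is much larger than their spacing.

We use the time variable $s=\int\dd t/\eta$. Its total range is at most $CL$, and $e^{-\kappa(s-s')}=\eta_t/\eta_{t'}$. An \emph{extended diagram} is a diagram multiplied by tadpoles.

\begin{lem}\label{l:ito}
Along a characteristic, every extended diagram satisfies
\[
\dd\Gamma=(-\kappa w\Gamma+\mathcal L\Gamma)\,\dd s+\eta^{-1/2}\sum_{I_V}\partial_i\Gamma\,\dd B_i ,
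\]
where $\partial_iu=-u\tY_iu$ and $\partial_iu^*=-u^*\tY_iu^*$. The number $w=w(\Gamma)$ is at least one sixth of the number of letters in long loops. The term $\mathcal L\Gamma$ is a combination of extended diagrams of degree at most $\deg\Gamma+2$, with deterministic coefficients of total size at most $C(\deg\Gamma)^2$. Each of them arises by one of four moves.
\begin{enumerate}
\item An ordinary chord is inserted. At most two tadpoles become loops.
\item The number of loops increases by one.
\item The number of tadpoles increases by one.
\item Two traces merge, and the coefficient has an extra factor $k^{-2}$. At most one chord, two loops and two tadpoles are lost.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\dd(H-z)=\sum_{I_V}(Y_i-a_i)\dd B_i+\mu\,\dd t$. Write the second order term of It\^o's formula as
\[
\frac12\Big(\sum_{I_V}-\sum_{I_W}\Big)\partial_i^2+\frac12\sum_{I_W}\partial_i^2 .
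\]
The first part is move (1). Evaluate the second part by \eqref{rule}. Derivatives in different traces give move (4), and derivatives in different segments of one loop give move (2). Two derivatives in the same segment produce a factor $\tau(u^j)$ or its conjugate; here we use $v=\Im u$. The terms with $j=1$ combine with the drift $\mu\,\dd t$ into $\tau(u)-\mu$. This is move (3).

The drift of $a$ replaces a letter $\tY_i$ by $-\tau(v\tY_i)$. For an ordinary chord this concerns only the sum over $I_V$, which is an ordinary chord plus a sum over $I_W$. The latter gives move (4). If the letter was not alone in its loop, the remaining term is move (2). If its loop was $\tau(f\tY_i)$, we get $-\tau(f)\tau(v\tY_i)$, which is move (3) unless $f=v$. For $f=v$ we use $\tau(v)=\kappa+\Im(\tau(u)-\mu)$. This gives move (3) and the term $-\kappa\Gamma$, which adds $1$ to $w$. In all these operations, every loop keeps a segment of degree at least two.

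It remains to count the explicit powers of $\eta$. The segments $u^j$ and $u^{*j}$ contribute $j$ to $w$, the segment $v$ contributes $1$, a letter $-1/2$, and a trace $-1$. A loop with $r\ge2$ letters thus contributes at least $r/2-1$, and this is at least $r/6$ when $r\ge3$. Tadpoles and loops with one letter contribute nonnegative amounts, except for $\tau(v\tY_i)$. Its contribution $-1/2$ is outweighed by the term found above.
\end{proof}

Suppose that the frame is regular at time $t_0$. Let $\zeta$ be the infimum of the later times at which it is not regular. By continuity, it is still regular at $\zeta$. Condition on $\mathcal F_{t_0}$ and put $e_\Gamma(t)=\E[\Gamma(t);\zeta>t]$. Optional stopping gives
\begin{equation}\label{duh}
e_\Gamma(t)=e^{-\kappa w(s-s_0)}\Gamma(t_0)+\int_{s_0}^se^{-\kappa w(s-s')}e_{\mathcal L\Gamma}(t')\,\dd s'-\E\big[e^{-\kappa w(s-s_\zeta)}\Gamma(\zeta);\zeta\le t\big].
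\end{equation}
We call the last term a \emph{boundary term}. We iterate \eqref{duh}, starting from a diagram with $m=O(\ell)$ chords and degree at most $2L^3$. After $n=O(\ell)$ moves, the coefficients, the time integrals and the growth of $2^{\deg}$ amount to a factor $L^{O(\ell)}\le N$.

The iteration can be stopped after $O(\ell)$ moves. To see this, let $n_j$ count the moves of type $(j)$. There are no more loops than letters, so $n_2\le2(m+n_1+n_4)$. The number $n_0$ of tadpoles present is at least $n_3-2n_1-2n_4$. Hence $n\le C(m+n_0+n_1+n_4)$. If $n/\ell$ is a large enough constant, then one of $n_0$, $n_4$ and the number of chords is a large multiple of $\ell$. We then use $\mathbf S$, the factor $k^{-2n_4}$, or \eqref{big}, respectively. So for any constant $C'$ there is $n=O(\ell)$ such that
\begin{equation}\label{rem}
\text{the terms with $n$ moves contribute at most }2^{\deg\Gamma}N^{-C'} .
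\end{equation}

We now choose the bound to be propagated. Let $m_0=1000D'\ell$ and $m_1=2^{80A}m_0$, and put
\[
\Psi(m):=K^{-\varphi(m)},\qquad\varphi(0)=0,\qquad\varphi'(x)=\Big(A-\frac1{80}\log_2^+\frac x{m_0}\Big)_+ .
\]
Thus $\Psi(m)=\delta^m$ for $m\le m_0$, and $\Psi$ is constant beyond $m_1$. We have
\[
2\varphi(m)-\varphi(2m)=\int_0^m\big(\varphi'(x)-\varphi'(x+m)\big)\dd x\le\frac1{80}\int_0^m\log_2\Big(1+\frac mx\Big)\dd x=\frac m{40}.
\]
Consequently
\begin{equation}\label{Psi}
\Psi(2m)\le K^{m/40}\Psi(m)^2,\qquad\delta\Psi(m-1)\le\Psi(m)\le\Psi(m-1).
\end{equation}
A frame satisfies $\mathbf P$ if $[\Gamma]\le\Psi(m)$ for $m\le10^4m_1$. If $\mathbf S$ also holds, Lemma~\ref{l:amp} extends this bound to all $m=O(\ell)$.

\begin{lem}\label{l:exp}
Assume $\mathbf S$ and $\mathbf P$ at time $t_0$. Let $t\ge t_0$ satisfy $\eta_t\ge\eta_{t_0}/K$ and $\P(\zeta\le t\mid\mathcal F_{t_0})\le e^{-L^4}$. Then every diagram with $1\le m=O(\ell)$ and degree at most $2L^3$ obeys
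\[
|e_\Gamma(t)|\le N^C2^{\deg\Gamma}\,\Psi(m)\,(\eta_t/\eta_{t_0})^{m/36}.
\]
\end{lem}

\begin{proof}
Iterate \eqref{duh}. Stop expanding a term as soon as it has fewer than $m/6$ letters in long loops, or when \eqref{rem} applies. The boundary terms are negligible by the crude bound. The terms in \eqref{rem} are negligible if $C'$ is large. Two kinds of terms remain.

A term that reaches time $t_0$ has had $w\ge m/36$ throughout, so it carries the factor $(\eta_t/\eta_{t_0})^{m/36}$. It has at least $m-n_4$ chords, and $k^{-2n_4}\Psi((m-n_4)_+)\le\Psi(m)$ by \eqref{Psi}. Property $\mathbf P$ gives the required bound.

A term stopped by the first rule is evaluated in a regular frame, and it has at least $2(m-n_4)-m/6$ letters in short loops. Regard each short loop as one tensor, and all long loops together as another. By $\mathbf S$ and Lemma~\ref{l:open}, a short loop with $r$ letters has $[\,\cdot\,]\le C\delta^{0.6r}$. By Lemma~\ref{l:open} and \eqref{big}, the long part has $[\,\cdot\,]\le N$. With the factor $k^{-2n_4}$, these terms sum to at most
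\[
N^C2^{\deg\Gamma}\delta^{1.1m}\le N^C2^{\deg\Gamma}\Psi(m)K^{-m}.\qedhere
\]
\end{proof}

\section{Proof of Proposition~\ref{p}}\label{s:pro}

We use the final scales $y_j=K^j\delta^{-10}/N\le T$, with $j\ge0$. The characteristics of \emph{level} $j$ are those with labels
\[
(E_0,y_j),\qquad E_0\in N^{-20}\mathbb Z,\qquad|E_0|\le2-\varrho/2+j\ep .
\]
There are at most $\ell$ levels and at most $N^{21}$ characteristics. The initial condition is given by the next lemma, which is proved in the appendix.

\begin{lem}\label{l:init}
With probability at least $1-2N^{-D'}$, at time $0$ all these characteristics satisfy $[\Gamma]\le\delta^{1000m}$ for $m=O(\ell)$, and $[\,\cdot\,]\le C\ep$ for all tadpoles.
\end{lem}

Since $\sum_{I_V}a_i^2\le1/q$, with overwhelming probability all characteristics satisfy $|E_t-E_0|\le\ep^2$ for $t\le T$. Let $\Omega_j$ be the event on which this bound and the conclusions of Lemmas~\ref{l:glob} and~\ref{l:init} hold, and on which at every level $j'\ge j$
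\begin{itemize}
\item all characteristics are regular on $[0,T]$;
\item characteristics with adjacent labels satisfy $|z_t-z_t'|\le N^{-19}$ on $[0,T]$.
\end{itemize}
On $\Omega_{j+1}$, the energy of a characteristic of level $j$ is at all times within $N^{-19}$ of the energy of some characteristic of each higher level. By Lemma~\ref{l:W}, it then satisfies $\mathbf W$ whenever it is regular.

\subsection{One step of the flow}
For each characteristic, divide $[0,T]$ into intervals on which $\eta$ decreases by the factor $K$; the last one may be shorter. There are at most $\ell+1$ intervals. Let $\mathbf S_n$ be the property $\mathbf S$ with $\delta^\theta$ replaced by $(n+1)\delta^{\theta+0.05}$. For $n\le\ell+1$ this is at most $\delta^\theta/2$. By Lemmas~\ref{l:init} and~\ref{l:open}, $\mathbf S_0$ and $\mathbf P$ hold at time $0$.

\begin{lem}\label{l:step}
Let $[t_0,t_1]$ be one of these intervals for a characteristic of level $j$. Suppose that $\mathbf S_n$, with $n\le\ell$, and $\mathbf P$ hold at $t_0$, and that $\P(\Omega_{j+1}\mid\mathcal F_{t_0})\ge0.99$. Then, with conditional probability at least $1-N^{-D'}$, the frame is regular on $[t_0,t_1]$ and satisfies $\mathbf S_{n+1}$ at $t_1$. If $\eta_{t_1}=\eta_{t_0}/K$, it also satisfies $\mathbf P$ at $t_1$ on this event.
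\end{lem}

\begin{proof}
All probabilities are conditional on $\mathcal F_{t_0}$.

\emph{Step 1: short loops.} Apply the computation of Lemma~\ref{l:ito} to the quantities in $\mathbf S$. Before time $\zeta$, we bound their drifts and martingale coefficients by $\mathbf S$ and Lemma~\ref{l:open}. Up to factors $L^C2^{\deg}$, the bounds are as follows.
\[
\begin{array}{l|c|c|c|c}
&\theta&\text{new chord}&\text{other drift terms}&\text{martingale}\\\hline
\text{tadpole}&0.3&\delta^{1.2}&\delta^{0.6}&\delta^{1.1}\\
\text{one letter}&1.1&\delta^{1.35}&\delta^{1.4}&\delta^{1.2}\\
\text{two letters}&1.2&\delta^{1.8}&\delta^{1.5}+\delta^{2.2}&\delta^{1.35}
\end{array}
\]
Each of the other drift terms is a tadpole times a quantity of the same kind, or, in the last row, a product of two loops with one letter. Every entry is $O(\delta^{\theta+0.1})$. Since $w\ge0$ and $s$ has range at most $CL$, the martingale inequality shows that $\mathbf S_{n+1}$ holds up to time $\zeta\wedge t_1$ with overwhelming probability. The condition $\|H-z\|\le N$ holds with room to spare, because $\|H_{t_0}\|\le3$.

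Put $\vartheta_t=a(t)-a(t_0)$ and $r_t=\int_{t_0}^t\sum_{I_V}\vartheta_i\,\dd B_i$. By $\mathbf S$, $|\dd a|\le4\delta^{1.1}\sqrt\eta\,\dd s$. So up to time $\zeta\wedge t_1$, with overwhelming probability,
\begin{equation}\label{theta}
|\vartheta_t|\le\delta^{1.05}\sqrt{\eta_t},\qquad|r_t|\le\delta\eta_t .
\end{equation}

\emph{Step 2: regularity.} We prove that $\P(\zeta\le t)\le e^{-L^4}$, by induction over a grid of times with spacing $e^{-L^3}$. Suppose that this holds at a grid time $t>t_0$. Apply Lemma~\ref{l:exp} to $\Gamma\overline\Gamma$, where $3\ell<m\le6\ell$. Markov's inequality gives
\[
\P\big([\Gamma(t)]>\delta^{0.99m},\ \zeta>t\big)\le N^C\delta^{0.02m}\le N^{-2}.
\]
Let $\mathcal G$ be the event that $\zeta>t$, that \eqref{theta} holds, and that the frame at time $t$ satisfies $\mathbf W$ and $\mathbf L(0.99,6\ell)$. A union bound and the assumption on $\Omega_{j+1}$ give $\P(\mathcal G)\ge0.9$.

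Let $g=(B(t)-B(t_0))/\sqrt{t-t_0}$. The values of $g$ attained on $\mathcal G$ contain a set of Gaussian measure at least $0.9$. By isoperimetry, with overwhelming probability the value $g'$ of a path lies within $L^3$ of the value $g$ of some path in $\mathcal G$. Suppose that the primed path also obeys \eqref{theta}. Put $x=\sqrt{t-t_0}\,(g'-g)$, so that $|x|\le K\sqrt{\eta_t}$. The two frames at time $t$ are related by
\[
H'-E'=H-E+Y(x)+x\cdot\vartheta_t+r_t-r_t',\qquad a'-a=\vartheta'_t-\vartheta_t .
\]
By Lemma~\ref{l:stab}, the primed frame satisfies $\mathbf L(0.95,\ell)$.

Thus $\mathbf L(0.95,\ell)$ holds at time $t$ on $\{\zeta>t\}$, apart from an event of probability $Ce^{-L^5}$. At $t=t_0$ it holds by $\mathbf P$. During the next grid interval, with overwhelming probability, $H$, $z$ and $a$ move by at most $e^{-L^3/3}$. The diagrams with $m\le\ell$ and degree at most $L^3$ have Lipschitz constants at most $e^{L^2}$, so $\mathbf L(0.9,\ell)$ persists with strict inequalities. Together with Step 1, this shows that $\zeta$ falls in that grid interval with probability at most $Ce^{-L^5}$. There are at most $e^{L^3}$ grid intervals, which closes the induction.

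\emph{Step 3: recovering $\mathbf P$.} Let $m_0/2<m\le10^4m_1$. By Lemma~\ref{l:exp} for $\Gamma\overline\Gamma$ and by \eqref{Psi},
\[
\P\big([\Gamma(t_1)]>\Psi(m),\ \zeta>t_1\big)\le N^CK^{m/40-m/18}\le N^{C-10D'}.
\]
We take a union bound over the diagrams. Smaller values of $m$ follow by taking powers.
\end{proof}

\subsection{Induction over the levels}
Consider two characteristics of the same level with adjacent labels. Stop when one of them ceases to be regular, or when $|z_t-z_t'|$ reaches $N^{-19}$. Expand the resolvent at $z'$ in a power series around $z$, and use the bound in $\mathbf S$ for loops with one letter. In the equation for $a-a'$, the term $-\tau'(v')(a-a')\dd t/\eta'$ only decreases the norm. We obtain
\[
\dd|a-a'|\le C\delta N^{-19}\eta^{-3/2}\dd t,\qquad\text{hence}\qquad|a-a'|\le C\delta N^{-19}\eta^{-1/2}.
\]
The quadratic variation of $E_t-E_t'$ is therefore at most $CL\delta^2N^{-38}$. The initial value and the drift of $z-z'$ are $O(N^{-20})$. So with overwhelming probability the distance $N^{-19}$ is not reached while both frames are regular.

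Let $p_j=\P(\Omega_j^c)$. By Doob's inequality, we have $\P(\Omega_{j+1}\mid\mathcal F_t)\ge0.99$ for all $t$, except with probability $100p_{j+1}$. Applying Lemma~\ref{l:step} to all intervals of all characteristics of level $j$, we find
\[
p_j\le101p_{j+1}+N^{22-D'}.
\]
Above the highest level, $p_j\le4N^{-D'}$. Since $101^{\ell}\le N$, we conclude that
\begin{equation}\label{p0}
\P(\Omega_0^c)\le N^{24-D'} .
\end{equation}
On $\Omega_0$, every $E$ with $|E|\le2-\varrho$ is within $N^{-19}$ of the final energy of a characteristic of level $0$. Part (a) of Proposition~\ref{p} now follows from $\mathbf S$. Part (b) follows from \eqref{scales}, with $x$ the unit vector at the index $*$ and $o_E=\ep^{-4}a_*$.

\subsection{Centred diagrams}
Regularity gives only the factor $k^{-0.09}$ per chord at the final scale, which is too weak for part (c). We obtain the stronger bound by expanding all the way back to time $0$.

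Fix a characteristic of level $0$. For $i\in I_W$, let $\hat a_i$ solve the last equation of \eqref{char} with $\hat a_i(0)=0$. By \eqref{rule}, $\sum_{I_W}\tau(vY_i)^2=\tau(v^2)/(N^2\eta)$. Hence $|\hat a|\le\sqrt\eta$ as long as the frame is regular. A \emph{marked chord} is an ordinary chord whose letters with $i\in I_W$ are replaced by $(Y_i-\hat a_i)/\sqrt\eta$.

Lemma~\ref{l:ito} remains valid for diagrams that also contain marked chords. A marked chord is never lost in move (4), because the drift of the centring now acts in the same way on $I_V$ and $I_W$. At time $0$, a marked chord is an ordinary chord.

In a regular frame, expand the marked chords in $\hat a/\sqrt\eta$. This gives open diagrams tested against vectors of norm at most one. By Lemma~\ref{l:open}, the bounds \eqref{big} therefore persist, up to a factor $N$, in the presence of $O(\ell)$ marked chords. So does \eqref{rem}.

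Let $\Gamma$ have one or two chords, all marked, and degree at most $30$. Apply the iteration of \eqref{duh} to $|\Gamma|^{2p}$, with $p=O(\ell)$, $t_0=0$ and $t=T$. Every term has at least $2p$ marked chords. We use Lemma~\ref{l:init} at time $0$, and \eqref{p0} for the boundary terms. This gives
\[
\E\big[|\Gamma(T)|^{2p};\Omega_0\big]\le N^C(\delta^{2000p}+N^{-D'}).
\]
Take the smallest $p$ with $\delta^{1000p}\le N^{-D'/2}$. Then $|\Gamma(T)|\le\delta^{500}=k^{-50}$ except with probability $N^{C-D'/2}$. For large $D'$, we may take a union bound over $\Gamma$ and over the characteristics.

A letter of a centred diagram equals $Z-\tau(vZ)/\tau(v)$, where $Z$ is the corresponding letter of a marked chord. Hence the diagrams in (c), at $E=E_T$, are bounded combinations of those just estimated. Their Lipschitz constants in $E$ are at most $N^{10}$, so the bound extends to all $E$. This proves Proposition~\ref{p}. \qed

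\section{Lattice case}\label{s:lat}

\begin{proof}[Proof of Corollary~\ref{c}(b)]
Fix $W\ge1$. On $\{1,\dots,n\}^d$ consider
\[
H_S=\sum_{x\sim y}J_{xy}\,\vec\sigma_x\cdot\vec\sigma_y+\sum_x\vec f_x\cdot\vec\sigma_x,\qquad W^{-1}\le|J_{xy}|\le W,\quad|\vec f_x|\le W .
\]
Let $h=H_S/\|H_S\|$. Let the $b_a$ be the Pauli matrices on the face $x_1=1$, divided by $\sqrt{3n^{d-1}}$.

Given $Z$, put $e(x)=\max_a\|[\sigma_x^a,Z]\|_2$. On the face, $e(x)\le Cn^d\Delta(Z)$. The normalized partial trace of $\sigma_x^aH_S$ over the site $x$ is
\[
f_x^a+\sum_{y\sim x}J_{xy}\sigma_y^a=\frac14\sum_{b=0}^3\sigma_x^b\sigma_x^aH_S\sigma_x^b .
\]
Its commutator with $Z$ has norm at most $\|H_S\|(3e(x)+\Delta(Z))$. If $x_1<n$, exactly one neighbour $y$ of $x$ has $y_1=x_1+1$. Solving for $\sigma_y^a$ gives
\[
e(y)\le CW^2n^d\Big(\Delta(Z)+\max_{x_1'\le x_1}e(x')\Big).
\]
After $n$ layers we have $e(x)\le n^{Cn}\Delta(Z)$ everywhere, with $C=C(d,W)$. Hence $\|Z-\av Z\|_2\le n^{Cn}\Delta(Z)$, and Assumption~\ref{a} holds with $\ep=n^{-C_1n}$. For $d\ge2$ we have $n\log n=o(n^d)$, so \eqref{size} holds when $C_2$ is large.
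\end{proof}

\appendix
\section{Proofs of Lemmas~\ref{l:glob} and~\ref{l:init}}

\subsection{The limit of an infinite bath}
Keep the system fixed and let the bath dimension tend to infinity. The $X_a$ become free semicircular variables. Put $B_0=\sqrt{1-T+t}$ and $B_a=\sqrt\ep\,b_a$, and let $\mathcal S(X)=\sum_{a\ge0}B_aXB_a$. The limit $M(z)$ of $\EB G(z)$ is the unique solution with $\Im M>0$ of
\[
-M^{-1}=z-\ep h+\mathcal S(M);
\]
see \cite{HRS,MS}. The limit $\mathcal T$ of the map $X\mapsto\EB[G(z)XG(z')]$ satisfies
\[
\mathcal T=\mathcal C+\mathcal K\mathcal T,\qquad\mathcal C(X)=M(z)XM(z'),\qquad\mathcal K=\mathcal C\mathcal S .
\]
The matrix $m_\ep(z-\ep h)$ solves the equation for $M$ up to $O(\ep^2)$. The linearized equation is $1-m_{sc}^2+O(\ep)$, which is boundedly invertible in the bulk. By the contraction principle,
\begin{equation}\label{M}
M(z)=m_\ep(z-\ep h)+O(\ep^2),
\end{equation}
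and $M$ is Lipschitz in $z$ up to the real axis.

For a linear map $\Phi$ on system operators, consider the representations $\Phi(X)=\sum_jR_jXR_j'$. Let $\kn\Phi$ be the infimum, over these, of the largest of the four norms
\[
\Big\|\sum R_jR_j^*\Big\|,\quad\Big\|\sum R_j^*R_j\Big\|,\quad\Big\|\sum R_j'R_j'^*\Big\|,\quad\Big\|\sum R_j'^*R_j'\Big\| .
\]
This is a submultiplicative norm, and $\kn\Phi\le N^C\|\Phi\|_{2\to2}$. The map $\mathrm{tr}:X\mapsto\av X$ has norm one. Taking Gaussian combinations and using \eqref{NCK}, we can write
\begin{equation}\label{gauss}
\Phi(X)=\E[RXR'],\qquad\E\|R\|\|R'\|\le CL\kn\Phi .
\end{equation}
The next lemma is the only place where \eqref{PI} is used.

\begin{lem}\label{l:face}
Let $t=0$ and $cT\le\eta\le2T$. For segments $f,f'$, let $\Phi_\infty$ be the limit of $X\mapsto\EB[fXf']$. Then $\kn{(1-\mathrm{tr})\Phi_\infty}\le C2^{\deg f+\deg f'}\ep\eta$.
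\end{lem}

\begin{proof}
By Cauchy's formula, it suffices to show that $\kn{(1-\mathrm{tr})\eta\mathcal T}\le C\ep$ for $z,z'$ within $\eta/2$ of $E\pm\ii\eta$. If they lie in the same half-plane, then $\mathcal K=m_{sc}(z)^2+O(\ep)$ and $\kn{\mathcal T}\le C$. We treat the case $\Im z>0>\Im z'$; the other one follows by exchanging $M$ and $M^*$.

Write $M=M(E+\ii0)$, $P=\Im M$ and $Q=\mathcal S(P)=-\Im M^{-1}$. Both $P$ and $Q$ equal $\kappa+O(\ep)$, and $MQM^*=M^*QM=P$. With $R_a=MB_a$ and $\mathcal K_0(X)=\sum_aR_aXR_a^*$, we have
\[
\sum_aR_aPR_a^*=P,\qquad\sum_aR_a^*QR_a=Q .
\]
In particular $\kn{\mathcal K_0^j}\le C$ for all $j$. Consider the scalar product $(X,X')_*=\av{X^*QX'P^{-1}}$. By these two identities and the Cauchy--Schwarz inequality, $\mathcal K_0$ is a contraction for it. Expanding the square also shows that, for $X=ZP$,
\[
\Re(X,(1-\mathcal K_0)X)_*=\frac12\sum_a\|Q^{1/2}[R_a,Z]P^{1/2}\|_2^2=:\mathcal E .
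\]
The term $a=0$ gives $\|[M,Z]\|_2^2\le C\mathcal E$. The other terms then give $\sum_a\|[B_a,Z]\|_2^2\le C\mathcal E$. Since $\ep h=M^{-1}+E+\mathcal S(M)$, the Leibniz rule and the Cauchy--Schwarz inequality yield $\ep^2\|[h,Z]\|_2^2\le C\mathcal E$. By \eqref{PI},
\[
\mathcal E\ge c\ep^3\|Z-\av Z\|_2^2 .
\]

The orthogonal projection onto $P$ is $\Pi(X)=P\av{QX}/\av{QP}$, and it commutes with $\mathcal K_0$. On its kernel, $(1+\mathcal K_0)/2$ has norm at most $1-c\ep^3$. Define
\[
\mathcal Q:=\frac12\sum_{j\ge0}\Big[\Big(\frac{1+\mathcal K_0}2\Big)^j-\Pi\Big].
\]
Then $\mathcal Q(1-\mathcal K_0)=1-\Pi$. The $j$th term has $\kn{\cdot}\le\min\{C,N^Ce^{-c\ep^3j}\}$, so $\kn{\mathcal Q}\le CL\ep^{-3}\le\ep^{-4}$.

Now $(1-\mathcal K_0)\mathcal T=\mathcal C+(\mathcal K-\mathcal K_0)\mathcal T$, where $\kn{\mathcal K-\mathcal K_0}\le C\eta$. Moreover $\kn{\Pi-\mathrm{tr}}\le C\ep$. As $\eta\le2\ep^5$, we obtain
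\[
\kn{(1-\mathrm{tr})\eta\mathcal T}\le C\ep\,(1+\kn{\eta\mathcal T}).
\]
The resolvent identity gives $\av{\mathcal TX}=\av{X(M(z)-M(z'))}/(z-z')$, whence $\kn{\mathrm{tr}\,\eta\mathcal T}\le C$. Therefore $\kn{\eta\mathcal T}\le C$, and the lemma follows.
\end{proof}

\subsection{The polynomial method}
The following argument, due to \cite{CGTV,CGV}, gives errors that do not depend on the dimension of the system. Consider a linear combination of products of normalized traces of words in independent $q'\times q'$ GUE matrices. Suppose that the coefficients do not depend on $q'$, and that the total length of the words in each product is at most $n$. Suppose also that in each product $g_1$ of the traces have their limits subtracted. Let $\Xi(q')$ be $q'^{-g_0}$ times its expectation, where $g_0$ is an integer with $|g_0|\le n$.

\begin{lem}\label{l:poly}
If $|\Xi(q')|\le1$ for all integers $q'\ge q_0:=100n^2$, and $q\ge Cn^8$, then $|\Xi(q)|\le2q^{-g/2}$ with $g=(g_0+g_1)_+$.
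\end{lem}

\begin{proof}
By Wick's formula, $\Xi$ is a Laurent polynomial in $1/q'$ of degree at most $3n$. Since it is bounded as $q'\to\infty$, it is a polynomial. A trace minus its limit is $O(1/q')$ in every $L^p$, so this polynomial vanishes to order $g$ at zero. The points $1/q'$ are $q_0^{-2}$-dense in $[0,1/q_0]$. Markov's inequality for the derivative of a polynomial therefore bounds it by $2$ on that interval. The same inequality bounds its $g$th derivative by $2(18n^2q_0)^g$. Taylor's theorem concludes the proof.
\end{proof}

To apply the lemma, we replace each resolvent with $\Im z\ge\ep^{14}$, and each segment of degree at most $2L^3$ at time $0$, by a polynomial of degree $\ep^{-C}$. We choose it within $e^{-L^4}$ of the original function on $[-7/\ep,7/\ep]$. This interval contains the spectrum whenever all GUE matrices have norm at most $3$. For $q'\ge q_0$ the opposite event is negligible: the tail bound $e^{-cq'x^2}$ for the norm outweighs the growth $(Cx)^n$ of the polynomials. The approximation errors are negligible too. Below we always have $n\le\ep^{-C}$, so \eqref{size} ensures that $q\ge Cn^8$.

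\begin{proof}[Proof of Lemma~\ref{l:glob}]
Let $j=\lceil L\rceil$. Apply Lemma~\ref{l:poly} with $g_0=0$ and $g_1=2j$. It gives
\[
\E\Tr|\EB G(z)-M(z)|^{2j}\le N(C\ep^{-14}q^{-1/2})^{2j}\le N\ep^{6j}.
\]
By Markov's inequality, $\|\EB G-M\|\le\ep^2$ except with probability $N\ep^{2j}$. A net in $(t,z)$ and \eqref{M} give \eqref{glob}. The bound on $\|H_t\|$ follows from the concentration of the GUE norm and from \eqref{NCK}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:init}]
At time $0$ we have $a=0$ and $cT\le\eta\le2T$. On the event of Lemma~\ref{l:glob}, property $\mathbf W$ holds by Lemma~\ref{l:W}. On this event, Cauchy's formula gives the bound on tadpoles, and also
\begin{equation}\label{leaf}
\eta^{-1}\|\EB f-\av f\|\le C2^{\deg f}\ep\qquad\text{for every segment }f.
\end{equation}
It suffices to treat $\ell\le m=O(\ell)$. Call a chord \emph{special} if it is an observable chord, or if its two letters are consecutive in a loop. Put $\gamma=1/200$.

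Suppose first that at least $\gamma m$ chords are special. An observable letter has norm at most $\ep$. A special ordinary chord, together with the segment it encloses, is the matrix in \eqref{leaf}. That matrix needs no weights, so its two neighbouring factors $|u|^{1/2}$ can be used to bound the trace. The proof of \eqref{triv} now gives $[\Gamma]\le K^{Cm}\ep^{\gamma m}\le\delta^{1000m}$.

For all other diagrams we claim that
\begin{equation}\label{EG}
|\E\Gamma|\le2^{\deg\Gamma}\ep^{m/2}.
\end{equation}
If $\Gamma$ has fewer than $\gamma m$ special chords, the same proportion holds in $\Gamma\overline\Gamma$. So \eqref{EG} implies $\P([\Gamma]>\ep^{m/4})\le\ep^{\ell/2}$, and a union bound proves the lemma.

To prove \eqref{EG}, note that an ordinary chord is a product of two contractions. One is the $q\times q$ GUE contraction of the bath indices. The other is the map $1-\mathrm{tr}$ on the system indices. The bath contractions join the segments into cycles, called \emph{faces}; observable letters are counted as part of the segments. The \emph{length} $|\phi|$ of a face is the number of chord sides along it. Let $V$ be the number of loops. Normalizing the bath trace in each face leaves the factor $q^{-g_0}$, where
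\[
g_0=V+\sum_\phi\Big(\frac{|\phi|}2-1\Big)\ge V+\frac16\sum_{|\phi|\ge3}|\phi|-2\gamma m .
\]
The inequality holds because at most $2\gamma m$ faces have length at most one.

Call a face \emph{good} if it has length two, contains no observable letter, and borders two different chords. At most $2\gamma m+V$ faces of length two are not good. Each chord borders at most two faces. By Hall's theorem, we can therefore assign to each good face one of its chords, with no chord used twice. On the system indices, a good face and its chord act as $(1-\mathrm{tr})\Phi$, where $\Phi(X)=\EB[fXf']$. Write $\Phi=\Phi_\infty+(\Phi-\Phi_\infty)$ in every good face, and expand. This gives at most $2^m$ terms.

Consider a term with $n_\infty$ factors $\Phi_\infty$ and $g_1$ factors $\Phi-\Phi_\infty$. Put $g=(g_0+g_1)_+$. Adding up the lengths of all faces gives
\[
m-n_\infty+V\le g_1+2V+\frac12\sum_{|\phi|\ge3}|\phi|+4\gamma m\le3g+10\gamma m .
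\]
We bound the expectation of this term for an arbitrary bath dimension $q'\ge q_0$. Expand the differences $\Phi-\Phi_\infty$, and represent each $(1-\mathrm{tr})\Phi_\infty$ by \eqref{gauss}. This replaces the two segments of the face by $R$ and $R'$, and its chord by a pair of bath GUE insertions. Write the remaining chords as expectations of GUE insertions as well. Bounding each normalized trace by the product of the norms, and using Lemma~\ref{l:face}, we get
\[
C^m2^{\deg\Gamma}\eta^{-m-V}(L\ep\eta)^{n_\infty} .
\]
At $q'=q$, Lemma~\ref{l:poly} improves this bound by the factor $2q^{-g/2}$. Since $\ep\eta\ge\ep^7$, the term is at most
\[
2^{\deg\Gamma}(CL\ep)^m\ep^{-70\gamma m}\big(\ep^{-21}q^{-1/2}\big)^g\le2^{\deg\Gamma}2^{-m}\ep^{m/2}.
\]
Summing over the terms proves \eqref{EG}.
\end{proof}

\end{document}
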